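\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage{xspace}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\tdlc}{t.d.l.c.\@\xspace}
\newcommand{\defbold}{\textbf}
\newcommand{\inv}{^{-1}}
\newcommand{\triv}{\{1\}}
\newcommand{\con}{\mathrm{con}}
\newcommand{\lev}{\mathrm{lev}}
\newcommand{\prb}{\mathrm{par}}
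\newcommand{\nub}{\mathrm{nub}}
\newcommand{\cgrp}[1]{\overline{\langle #1 \rangle}}
\newcommand{\grp}[1]{\langle #1 \rangle}
\newcommand{\ol}[1]{\overline{#1}}

\begin{document}

\title[Higher-rank algebraic groups among t.d.l.c. groups]{A characterization of the higher-rank simple algebraic groups among totally disconnected locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nondiscrete topologically simple totally disconnected locally compact (\tdlc) group is a simple algebraic group of rank at least $2$ over a local field exactly when it contains a copy of $\Zb^2$ meeting every proper open subgroup trivially. In particular, such a group is algebraic if it has the Howe--Moore property and a discrete subgroup $\Zb^2$. There is a parallel characterization in terms of just infinite compact open subgroups. No linearity or geometric action is assumed, and fields of all characteristics are covered. We also show that a higher-rank simple $p$-adic group inside an arbitrary \tdlc group lies in an open subgroup that is $p$-adic analytic modulo a compact normal subgroup.
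\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a totally disconnected locally compact (\tdlc) group. We say $G$ is \defbold{algebraic of rank $r$} if $G \cong \mathbf{G}(k)/Z$, where $k$ is a nonarchimedean local field, $\mathbf{G}$ is an absolutely almost simple, simply connected $k$-group of $k$-rank $r \ge 1$, and $Z$ is the centre of $\mathbf{G}(k)$. The group $G$ has the \defbold{Howe--Moore property} if, in every continuous unitary representation without nonzero fixed vectors, all matrix coefficients vanish at infinity. An infinite profinite group is \defbold{just infinite} if its nontrivial closed normal subgroups are open.

Our main result is the following rank rigidity theorem.

\begin{thm}\label{mainthm}
Let $G$ be a nondiscrete topologically simple \tdlc group. Then the following are equivalent:
\begin{enumerate}[(i)]
\item $G$ is algebraic of rank at least $2$;
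\item $G$ has a subgroup $T \cong \Zb^2$ that meets every proper open subgroup of $G$ trivially;
\item $G$ is compactly generated, its compact open subgroups are just infinite, and it has a subgroup $T \cong \Zb^2$ no nontrivial element of which normalizes a compact open subgroup;
\item $G$ has the Howe--Moore property and a discrete subgroup isomorphic to $\Zb^2$.
\end{enumerate}
\end{thm}

Conditions (ii)--(iv) do not refer to a field, a prime or a root system; all of these are recovered from the action of $T$ on $G$ by conjugation. The first part of the proof also applies without simplicity, where it gives a $p$-adic counterpart of the Gleason--Yamabe theorem.

\begin{thm}\label{thm:padic}
Let $k$ be a finite extension of $\Qb_p$, and let $L$ be the group of $k$-points of an absolutely almost simple, simply connected $k$-group of $k$-rank at least $2$. For every continuous homomorphism from $L$ to a \tdlc group $G$, there are an open subgroup $O$ of $G$ containing the image and a compact normal subgroup $C$ of $O$ such that $O/C$ is a $p$-adic Lie group.
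\end{thm}

Both theorems fail in rank one: see Example~\ref{ex:sharp}.

\subsection{Context}

Work of Caprace--Monod \cite{CM} and Reid--Wesolek \cite{RW} reduces much of the study of compactly generated locally compact groups to their chief factors. Reid \cite{ReidAb} classified the abelian ones: in the second-countable case, those that are neither compact nor discrete are $\Rb^n$, $\Fb_p((z))$, $\Qb^n_p$ and the infinite local direct power $\Qb_p(\aleph_0)$. On the nonabelian side, the central objects are the nondiscrete compactly generated topologically simple groups. A basic problem is to say what distinguishes the algebraic groups among these. The known general answer, which we will use, assumes local linearity.

\begin{thm}[{Caprace--Stulemeijer \cite[Corollary~1.3]{CS}}]\label{thm:CS}
Let $G$ be a nondiscrete topologically simple \tdlc group, and suppose that some compact open subgroup of $G$ has a faithful continuous linear representation over a local field. If $G$ is compactly generated, or has no soluble open subgroup, then $G$ is algebraic.
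\end{thm}

Algebraic groups have the Howe--Moore property \cite{HM}; their proper open subgroups are compact and their compact open subgroups are just infinite (see \cite[Theorems~2.2 and~2.6]{CS}). These properties have been studied in their own right in \cite{CCLTV}, \cite{CDM1} and \cite{CRW2}. As far as we know, previous converses have assumed either an analytic structure or a geometry. The Howe--Moore $p$-adic Lie groups are determined in \cite{CCLTV}, and for groups acting on buildings see \cite{Cio} and \cite{CT}. Characterizations through actions on trees and on CAT(0) spaces are given in \cite{CDM2} and \cite{CM2}; for recent work on geometric rank rigidity, see \cite{RR}. Theorem~\ref{mainthm} needs no such assumption. Note that our rank hypothesis asks for commuting elements, so it is formally stronger than having flat-rank at least $2$.

Using \cite{CM}, simplicity can be removed from condition (ii).

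\begin{cor}\label{cor:quotient}
If a \tdlc group has a subgroup $\Zb^2$ meeting every proper open subgroup trivially, then it has a quotient that is algebraic of rank at least $2$.
\end{cor}

Shalom and Willis \cite{SW} describe the closure of the image of an $S$-arithmetic Chevalley group in a \tdlc group. Theorem~\ref{thm:padic} instead describes a neighbourhood of the image. It also shows which of the groups in Reid's list carry an irreducible action of $L$. (For actions of abelian groups, see Cornulier \cite{Cor}.)

\begin{cor}\label{cor:abelian}
Let $L$ be as in Theorem~\ref{thm:padic}, acting continuously on a second-countable locally compact abelian group $A$ that is neither compact nor discrete. If $A$ is a minimal closed normal subgroup of $A \rtimes L$, then $A \cong \Qb^n_p$ for some finite $n$.
\end{cor}

In Section~\ref{sec:nub} we show that the obstruction to closedness of the contraction groups of $T$ has a large normalizer. This leads to a system of root groups (Section~\ref{sec:roots}), which suffices in characteristic $0$. In characteristic $p$ we construct coordinates on the root groups in which the group law is rational, and then obtain a linear representation by an argument modelled on Weil's group chunk theorem \cite{Weil} (Section~\ref{sec:charp}). The proofs are completed in Section~\ref{sec:classification}.

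\section{Preliminaries}

\subsection{Notation and terminology}

Throughout, $G$ is a \tdlc group and $T \cong \Zb^2$ is a subgroup of $G$. We write $t(x) = txt\inv$. An element of $T$ is \defbold{primitive} if it generates a maximal cyclic subgroup.

The \defbold{contraction group} $\con(t)$ consists of those $x \in G$ with $t^n(x) \to 1$ as $n \to +\infty$, and $\prb(t)$ consists of those $x$ for which $\{t^n(x) \mid n \ge 0\}$ has compact closure. Put
\[
\lev(t) = \prb(t) \cap \prb(t\inv), \quad \nub(t) = \ol{\con(t)} \cap \lev(t), \quad G_t = \cgrp{\con(t),\con(t\inv)}.
\]
A compact open subgroup $U$ is \defbold{tidy} for $t$ if it minimizes the index $|t(U):t(U) \cap U|$. These notions, and the results below, apply equally to the action of $t$ on closed invariant subgroups and their quotients.

A subgroup is \defbold{commensurated} by $g$ if it is commensurable with its $g$-conjugate. If a subgroup is commensurated by the whole group and has countably many conjugates, then it has countable index in its abstract normal closure, since each finite product of conjugates lies in finitely many cosets.

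\subsection{Contraction groups and tidy subgroups}

\begin{lem}[{\cite{BW}, \cite{Jaw}, \cite{Gl}, \cite[\S2]{CRW}, \cite[Corollary~1.3]{ReidFlat}}]\label{lem:tidy}
Let $t \in G$.
\begin{enumerate}[(i)]
\item The group $\prb(t)$ is closed and normalizes $\con(t)$.
\item If $H$ is a closed $t$-invariant subgroup and $t^n(x)H \to H$ in $G/H$, then $x \in \con(t)H$.
\item The group $\nub(t) = \nub(t\inv)$ is the intersection of the tidy subgroups for $t$, and $\con(t) \cap \nub(t)$ is dense in it.
\item The group $G_t$ has open normalizer. If $G_t = \triv$, then $t$ normalizes arbitrarily small compact open subgroups.
\item We have $\nub(t) = \triv$ if and only if $\con(t)$ is closed. In this case multiplication maps $\con(t) \times \lev(t) \times \con(t\inv)$ homeomorphically onto an open subset of $G$, and there are arbitrarily small tidy subgroups. Each tidy subgroup $U$ is the product of its intersections with the three factors, and $t$ maps $U \cap \con(t)$ into itself and $U \cap \lev(t)$ onto itself.
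\end{enumerate}
\end{lem}

We refer to the three factors of an element in (v) as its \defbold{$t$-components}.

\begin{lem}[{\cite{Willis}, see also \cite[\S2]{SW}; \cite[Corollary~1.7]{ReidFlat}}]\label{lem:flat}
There is a subgroup $U$ that is tidy for every element of $T$. It is a product of finitely many closed subgroups $B$, each admitting a homomorphism $\rho_B: T \to \Zb$ such that $t(B) \le t'(B)$ exactly when $\rho_B(t) \ge \rho_B(t')$. If $\nub(t) = \triv$ for all $t \in T$, then $U$ can be taken arbitrarily small.
\end{lem}

\begin{lem}[{Gl\"ockner--Willis \cite[Theorems A and B, Propositions 1.1 and 3.1]{GW}}]\label{lem:GW}
Let $N$ be a \tdlc group contracted by an automorphism $t$.
\begin{enumerate}[(i)]
\item $N$ is the direct product of its torsion subgroup, which has finite exponent, and of unipotent $p$-adic algebraic groups for finitely many primes $p$.
\item If $W \le N$ is closed and $t(W) \le W$, then $\bigcup_{n} t^{-n}(W)$ is closed and $W$ is open in it.
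\item The modulus $\Delta(N)$ of $t\inv$ on $N$ is an integer, and $\Delta(N) > 1$ if $N \neq \triv$.
\end{enumerate}
\end{lem}

Note that $\Delta(H) < \Delta(N)$ for a proper closed invariant subgroup $H$. Indeed, take $W$ compact and open in $N$ with $t(W) \le W$. Then $\Delta(H) = |H \cap W: H \cap t(W)| \le \Delta(N)$, and equality would make $H \cap W$ dense in $W$.

\begin{lem}\label{lem:prop}
Suppose that $\nub(t) = \triv$, that the compact subgroups of $\con(t^{\pm 1})$ are pro-$p$, and that an open subgroup of $\lev(t)$ acts faithfully on $\con(t) \times \con(t\inv)$. Then $G$ has an open pro-$p$ subgroup. If $\con(t)$ and $\con(t\inv)$ are $p$-adic Lie groups, then so is $G$.
\end{lem}

\begin{proof}
Fix compact open subgroups $W^{\pm}$ of $\con(t^{\pm 1})$ with $t^{\pm 1}(W^{\pm}) \le W^{\pm}$. If $U$ is a small enough tidy subgroup, then $U^0 = U \cap \lev(t)$ acts faithfully and preserves each coset of $t^{\pm 1}(W^{\pm})$ in $W^{\pm}$. Being $t$-invariant, it also preserves the images of these cosets under all powers of $t$. By coprime action, a pro-$q$ subgroup of $U^0$ with $q \neq p$ fixes a point in each such coset. Its fixed points are then dense in $\con(t^{\pm 1})$, so it is trivial. Thus $U^0$ is pro-$p$.

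Now $U = AB$, where $A = U \cap \con(t)$ and $B = U \cap \prb(t\inv)$ are pro-$p$ and $A \cap B = \triv$. Haar measure on $U$ is the image of Haar measure on $A \times B$. Hence each tidy $U' \le U$ has index $|A:A \cap U'||B:B \cap U'|$, a power of $p$, and $U$ is pro-$p$.

In the Lie case, $U^0$ acts faithfully on the sum of the two Lie algebras and so is analytic. Then $U$ is a product of finitely many procyclic groups, so it is analytic by \cite[Theorem~3.17 and Corollary~8.33]{DDMS}.
\end{proof}

\section{Nubs in rank two}\label{sec:nub}

Given a profinite group $Q$ on which $T$ acts, write $Q_t$ for the closure of the contraction group of $t$ on $Q$. By Lemma~\ref{lem:tidy}, $Q_t = Q_{t\inv}$ is normal in $Q$, and its formation commutes with taking quotients. For primitive $s \in T$, say $Q$ is \defbold{$s$-ergodic} if $Q_t = Q$ for all $t \in T \setminus \grp{s}$.

Let $Z_s$ be the closed subgroup of $G$ generated by the $s$-ergodic compact $T$-invariant subgroups. These all lie in $\nub(t)$ whenever $t \notin \grp{s}$. Thus $Z_s$ is itself compact and $s$-ergodic.

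\begin{lem}\label{lem:normalizer}
The group $Z_s$ is normalized by $G_s$ and by every compact $T$-invariant subgroup.
\end{lem}

\begin{proof}
Suppose that $B$ is a subgroup such that
\begin{enumerate}[(a)]
\item $B \le \lev(t)$ for some $t \in T \setminus \grp{s}$;
\item for each $t' \in T$, either $B \le \prb(t')$ or $B \le \prb(t'^{-1})$.
\end{enumerate}
By (a), $B$ normalizes $\nub(t)$. Hence there is a smallest compact $T$-invariant subgroup $Q \ge Z_s$ normalized by $B$. For $t' \notin \grp{s}$ the group $Q_{t'} = Q_{t'^{-1}}$ contains $Z_s$, and is normalized by $B$ because of (b). So $Q$ is $s$-ergodic, that is, $Q = Z_s$, and $B$ normalizes $Z_s$.

Compact $T$-invariant subgroups satisfy (a) and (b). Next apply Lemma~\ref{lem:flat} to the action of $T$ on $N = \ol{\con(s)}$. Each factor $B$ satisfies (b), and is normalized by the nontrivial group $\ker \rho_B$. If $\ker\rho_B \not\le \grp{s}$, this gives (a). Otherwise $B \le N \cap \lev(s) = \nub(s)$; as this group is compact and $T$-invariant, (a) holds again. The normalizer of $Z_s$ in $N$ is therefore open and $s$-invariant, so it contains $\con(s)$. The same argument applies to $s\inv$.
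\end{proof}

\begin{lem}\label{lem:detect}
Let $C$ be a compact normal subgroup of $G$ containing $Z_s$ for every primitive $s$. Then every $t \in T$ has trivial nub on $G/C$.
\end{lem}

\begin{proof}
Suppose that the nub $Q/C$ of $t$ on $G/C$ is nontrivial. We claim that it has a nontrivial $s$-ergodic quotient $Q'$ for some $s$. This is clear if $(Q/C)_s = Q/C$ for all primitive $s$. Otherwise choose $s$ so that $Q' = (Q/C)/(Q/C)_s$ is nontrivial. Given $t' \notin \grp{s}$, each of $s$ and $t'$ preserves arbitrarily small open subgroups of $Q'' = Q'/Q'_{t'}$. An $s$-invariant open subgroup thus has a finite $\grp{t'}$-orbit, so $\grp{s,t'}$ also preserves arbitrarily small open subgroups. Since $\grp{s,t'}$ has finite index in $T$, we get $Q'' = Q''_t = \triv$. This proves the claim.

By compactness there is a minimal closed $T$-invariant subgroup $P$ of $Q$ mapping onto $Q'$. For $t' \notin \grp{s}$ the group $P_{t'}$ also maps onto $Q'$, so $P$ is $s$-ergodic. Then $P \le Z_s \le C$, a contradiction.
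\end{proof}

\begin{prop}\label{prop:closed}
Let $G$ and $T$ satisfy (ii) or (iii) of Theorem~\ref{mainthm}.
\begin{enumerate}[(i)]
\item $G$ is compactly generated, and no nontrivial element of $G$ has open centralizer.
\item Every nontrivial closed $T$-invariant subgroup with open normalizer is open and noncompact.
\item For $t \in T \setminus \triv$, the group $G_t$ is open and $\nub(t) = \triv$.
\end{enumerate}
\end{prop}

\begin{proof}
Under condition (ii) of the theorem we have $G = \grp{t,U}$ for every $t \in T \setminus \triv$ and every compact open subgroup $U$. So $G$ is compactly generated, and $t$ does not normalize $U$. Under either condition, the rest of (i) is \cite[Theorem~4.8]{BEW}.

Let $H$ be a subgroup as in (ii). Under condition (ii) of the theorem, $H$ is normal, so $H = G$. Under condition (iii), $H$ is open or discrete, and the latter is impossible because the elements of $H$ would have open centralizers. In both cases $H$ is noncompact, since $T$ normalizes no compact open subgroup.

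By Lemma~\ref{lem:tidy}(iv), it follows that $G_t$ is open. Each $Z_s$ then has open normalizer by Lemma~\ref{lem:normalizer}, so it is trivial by (ii). Now apply Lemma~\ref{lem:detect}.
\end{proof}

\section{Root groups}\label{sec:roots}

\subsection{The root decomposition}

In this subsection we assume only that $\nub(t) = \triv$ for all $t \in T$. From now on ``tidy'' means tidy for all of $T$, and $U$ is a tidy subgroup.

Given a surjective homomorphism $\chi: T \to \Zb$, let $s_\chi$ be a generator of $\ker\chi$ and put
\[
V_\chi = \con(t) \cap \lev(s_\chi) \quad (\chi(t) > 0), \qquad U_\chi = U \cap V_\chi.
\]
Contraction is uniform on compact subsets of $\con(t)$, so $V_\chi$ is contracted by $t^ms^n_\chi$ whenever $m > 0$. Thus $V_\chi$ does not depend on $t$. We call $\chi$ a \defbold{root} if $V_\chi \neq \triv$, and call $t \in T$ \defbold{generic} if no root vanishes on it. An \defbold{interval} is the set $I$ of all roots in some closed sector of the plane $\mathrm{Hom}(T,\Rb)$ of angle less than $\pi$. Fix an orientation of this plane, and let $N_I = \prod_{\chi \in I}V_\chi$, with the product taken in angular order.

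\begin{lem}\label{lem:roots}\
\begin{enumerate}[(i)]
\item There are finitely many roots. If $H \le \con(t)$ is closed and $T$-invariant, then multiplication in angular order is a homeomorphism $\prod_{\chi(t) > 0}(H \cap V_\chi) \to H$, and it maps $\prod_{\chi(t)>0}(H \cap U_\chi)$ onto $H \cap U$.
\item For each interval $I$, the set $N_I$ is a closed subgroup. Deleting an extreme root of $I$ gives a normal subgroup of $N_I$.
\item The group $U_0 = U \cap \lev(t)$ is the same for all generic $t$. It is $T$-invariant and normalizes each $U_\chi$, and $U \cap \lev(s_\chi) = U_\chi U_0U_{-\chi}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We show by induction on $\Delta(H)$ that $H$ has a finite decomposition of this form. For $s \in T$, the set
\[
(H \cap \con(s))(H \cap \lev(s))(H \cap \con(s\inv))
\]
is open in $H$ and $t$-invariant, so it equals $H$. If for some $s$ all three factors are proper subgroups, apply the inductive hypothesis to them; their roots satisfy $\chi(s) > 0$, $\chi(s) = 0$ and $\chi(s) < 0$ respectively. Otherwise, for every $s$ one factor is $H$, and the modulus of $s$ on $H$ determines which. These moduli are integers or reciprocals of integers, so they form a cyclic group, and $H \le V_\chi$ for a single $\chi$. Finally, every root is positive on one of $a^{\pm 1},b^{\pm 1}$, where $T = \grp{a,b}$.

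(ii) Suppose $I$ has extreme roots $\chi \neq \psi$. Choose $t$ positive on $I$, and choose $s_\chi$ and $s_\psi$ nonnegative on $I$. By (i), $N_I = \con(t) \cap \prb(s_\chi) \cap \prb(s_\psi)$. Deleting $\chi$ gives $N_I \cap \con(s_\chi)$, which is normal.

(iii) If $x \in U \cap \lev(t)$, then $t^n(x) \in U$ for all $n$, so for each $s \in T$ the $s$-components of $x$ lie in $\lev(t)$. For generic $t$ we have $\con(s^{\pm 1}) \cap \lev(t) = \triv$ by (i), so $x \in \lev(s)$ for all $s$. This gives the assertions about $U_0$. For the last assertion, use the same observation with $t = s_\chi$ and $s$ generic.
\end{proof}

The kernels of the roots divide the generic elements into finitely many \defbold{chambers}. Let $t$ and $t'$ lie in adjacent chambers, separated by the ray through $s = s_\psi$, with $\psi(t) > 0$. Then
\begin{equation}\label{eq:wall}
\con(t^{\pm 1}) = \con(s^{\pm 1})V_{\pm\psi}, \qquad \con(t'^{\pm 1}) = \con(s^{\pm 1})V_{\mp\psi}.
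\end{equation}

\subsection{Generation by commutators}

For the rest of this section, $G$ and $T$ satisfy (ii) or (iii) of Theorem~\ref{mainthm}. Given a root $\theta$, put
\[
E(U) = \cgrp{U_\chi \mid \chi \text{ a root}}, \qquad F_\theta(U) = \cgrp{U_\chi \mid \chi \neq \pm\theta}.
\]
Both are normal in $U$; for the second, note that it is topologically generated by the groups $U \cap \con(s^{\pm 1}_\theta)$. For generic $t$ with $\theta(t) > 0$, put
\[
N^\theta(t) = \cgrp{V_\chi \mid \chi(t) > 0, \ \chi \neq \theta}, \qquad D_\theta(t) = V_\theta \cap N^\theta(t).
\]
The group $N^\theta(t)$ is topologically generated by the groups $\con(t) \cap \con(s^{\pm 1}_\theta)$, which are normalized by $V_\theta$. So it is normal in $\con(t)$, with quotient $V_\theta/D_\theta(t)$.

\begin{prop}\label{prop:perfect}
Let $\theta$ be a root.
\begin{enumerate}[(i)]
\item $V_\theta$ is topologically generated by the groups $D_\theta(t)$.
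\item Both $F_\theta(U)$ and $\ol{[E(U),E(U)]}$ contain an open subgroup of $V_\theta$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $D$ be the closed subgroup generated by the $D_\theta(t)$; it is normal in $V_\theta$. For each generic $t$ with $\theta(t) > 0$ there is a continuous $T$-equivariant homomorphism $\pi_t: \con(t) \to V_\theta/D$ that extends the quotient map on $V_\theta$ and kills the other root groups. Define $\pi: U \to V_\theta/D$ by applying $\pi_t$ to the first $t$-component.

The map $\pi$ does not depend on $t$. Indeed, in the situation of \eqref{eq:wall} with $\theta(s) > 0$, the first $t$-component and the first $t'$-component both differ from the first $s$-component by an element of $V_{\pm\psi}$, and $\psi \neq \pm\theta$. For any root $\chi \neq \pm\theta$ we can choose $t$ positive on both $\chi$ and $\theta$. Hence $\pi$ is invariant under left multiplication by $F = F_\theta(U)$.

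Now let $s = s_\theta$ and $U^s = U \cap \lev(s)$. Let $\Lambda$ be the closed subgroup generated by the groups $s^n(F \cap U^s)$ for $n \in \Zb$. It is normal in $U^s$. The restriction of $\pi$ to $U^s$ is $s$-equivariant, so it is invariant under left multiplication by $\Lambda$. In particular $\Lambda \cap V_\theta \le D$. Consider
\[
J = F\Lambda = (U \cap \con(s))\,\Lambda\,(U \cap \con(s\inv)).
\]
This is a closed normal subgroup of $U$, nontrivial because $G_s \neq \triv$, and $J \cap V_\theta \le D$. The displayed factorization shows that $s$ commensurates $J$.

Under condition (iii) of the theorem, $J$ is open. Under condition (ii), $J$ is commensurated by $\grp{s,U} = G$, so it has countable index in its normal closure. That normal closure is dense, so it contains every contraction group \cite[Corollary~1.2]{CRW}. By the Baire category theorem, $J \cap V_\theta$ is open in $V_\theta$. In both cases $D$ is open in $V_\theta$ and $T$-invariant, so $D = V_\theta$.

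(ii) Let $N = \con(t)$, with $t$ generic and $\theta(t) > 0$. The nub of $s$ on $N/\ol{[N,N]}$ is compact and contracted by $t$, so it is trivial. By Lemma~\ref{lem:tidy}(v), the images of $V_\theta$ and $N^\theta(t)$ in this quotient intersect trivially. Hence $D_\theta(t) \le \ol{[N,N]}$.

By Lemma~\ref{lem:GW}(ii), $F_\theta(U)$ contains an open subgroup of $N^\theta(t)$, and $\ol{[U \cap N,U \cap N]}$ is open in $\ol{[N,N]}$. So the two groups in the statement contain a common open subgroup of each $D_\theta(t)$. We may take these subgroups to be mapped into themselves by a fixed $a \in T$ with $\theta(a) > 0$. By (i) and Lemma~\ref{lem:GW}(ii), the closed subgroup they generate is open in $V_\theta$.
\end{proof}

\begin{prop}\label{prop:types}
There is a prime $p$ such that $G$ has an open pro-$p$ subgroup and one of the following holds:
\begin{enumerate}[(a)]
\item $G$ is a $p$-adic Lie group;
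\item every root group is nilpotent of $p$-power exponent.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\chi$ be a root and let $M = \con(s^{\pm 1}_\chi)$. Deleting the roots of $M$ one at a time, starting with the one furthest from $\chi$, gives a chain $M = M_1 \ge M_2 \ge \dots \ge \triv$. By Lemma~\ref{lem:roots}(ii), both $M_i$ and $M_{i+1}V_\chi$ are normal in $M_iV_\chi$, so $[V_\chi,M_i] \le M_{i+1}$. By Proposition~\ref{prop:closed}, $V_\chi$ acts faithfully on the product of the two groups $M$. Hall's theorem on stability groups \cite{Hall} now shows that $V_\chi$ is nilpotent.

Each $N_I$ is generated by nilpotent subnormal subgroups, so it is locally nilpotent. By Lemma~\ref{lem:GW}(i) it is a direct product $\prod_\tau N^\tau_I$, where the \defbold{type} $\tau$ is ``$p$-adic'' or ``$p$-torsion'' for some prime $p$. Closed $T$-invariant subgroups decompose compatibly.

Let $\tau \neq \tau'$. If $\chi \neq -\psi$, then $V^\tau_\chi$ and $V^{\tau'}_\psi$ lie in a common $N_I$, and so commute. By Proposition~\ref{prop:perfect}(i) we have $V^\tau_\theta \le \cgrp{V^\tau_\chi \mid \chi \neq \pm\theta}$, so they also commute when $\chi = -\psi$. The groups $G^\tau = \cgrp{V^\tau_\chi \mid \chi \text{ a root}}$ therefore commute pairwise and are normalized by $T$ and $U$. By Proposition~\ref{prop:closed}, each is trivial or open, and at most one is open. Thus only one type occurs, and Lemma~\ref{lem:prop} completes the proof.
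\end{proof}

\section{Characteristic $p$}\label{sec:charp}

In this section we assume case (b) of Proposition~\ref{prop:types}. We take $U$ to be pro-$p$, and write $E = E(U)$ and $K = \Fb_p((z))$.

\subsection{Bounded generation}

A \defbold{word map} is the product map $U_{\chi_1} \times \dots \times U_{\chi_m} \to E$ associated to a finite sequence of roots.

\begin{lem}\label{lem:bounded}
The group $E$ is topologically finitely generated and is the image of a word map. It is commensurated by $T$ and has no soluble open subgroup.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:perfect}(ii), $E/\ol{[E,E]}$ is finite. So the pro-$p$ group $E$ is topologically generated by finitely many elements $x_1,\dots,x_d$ of $\bigcup_\chi U_\chi$, and
\[
\ol{[E,E]} = \{[g_1,x_1]\cdots[g_d,x_d] \mid g_i \in E\}
\]
by the proof of \cite[Proposition~1.19]{DDMS}. Each element of $E$ is thus a product of boundedly many $U$-conjugates of the $x^{\pm 1}_i$. By Lemma~\ref{lem:roots}, each such conjugate is a product of boundedly many elements of $\bigcup_\chi U_\chi$. Hence there is a surjective word map $\omega: X \to E$.

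Let $U' \le U$ be tidy and let $u \in U_\theta$. Since $u$ normalizes $\con(s^{\pm 1}_\theta)$, it conjugates $F_\theta(U_1)$ into $E(U')$ for all small enough tidy $U_1$. By Proposition~\ref{prop:perfect}(ii), $F_\theta(U_1)$ contains $E(U_2)$ for some tidy $U_2$. By induction on word length, every element of $E$ conjugates some $E(U_2)$ into $E(U')$. Consequently, for each $x \in X$ we have $\omega(x'x) \in E(U')\omega(x)$ for all $x'$ near $1$. As $X$ is compact, $E(U')$ is open in $E$.

Since $t(E) = E(t(U))$, it follows that $T$ commensurates $E$. Every open subgroup of $E$ contains some $E(U')$, and so, by the first paragraph, the closure of its commutator subgroup is open. As $E$ is infinite, no open subgroup is soluble.
\end{proof}

\subsection{Polynomial functions}

For a root group $V$, let $\Oc(V)$ be the algebra of continuous functions $V \to K$ that lie in a finite-dimensional space invariant under $T$ and under left and right translations. This is a Hopf algebra of representative functions. For a product $Y$ of root groups, such as $N_I$, let $\Oc(Y)$ be the tensor product of the algebras of the factors. We call its elements \defbold{polynomial}, and call a map between two such products polynomial if it pulls polynomial functions back to polynomial functions.

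Suppose a finite-dimensional space of functions on a group is invariant under a contracting automorphism. The functions in it that vanish near $1$ form an invariant subspace and vanish on a common neighbourhood, so they are zero. In particular, a polynomial function that vanishes on a nonempty open set is zero, and $\Oc(Y)$ is an integral domain.

For a function $h$ on a group, put $\delta h(x,y) = h(xy) - h(x) - h(y)$. For functions of two variables, $\delta_1$ and $\delta_2$ denote this operation in the first and second variable.

\begin{lem}\label{lem:biadditive}
Let $\chi \neq \pm\psi$ be roots and let $\Phi: V_\chi \times V_\psi \to K$ be continuous. Suppose that the translates of $\Phi$ under the diagonal action of $T$ span a finite-dimensional space, and that $\delta_1\Phi$ and $\delta_2\Phi$ are polynomial. Then $\Phi$ is polynomial.
\end{lem}

\begin{proof}
Choose $a,b \in T$ with $\chi(a) > 0 = \psi(a)$ and $\psi(b) > 0 = \chi(b)$. Choose nonzero polynomials $P,Q$ over $K$ such that $P(a)$ and $Q(b)$, acting diagonally, annihilate $\Phi$.

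\emph{Claim: The continuous biadditive functions $\Psi: V_\chi \times V_\psi \to K$ annihilated by $P(a)$ and $Q(b)$ form a finite-dimensional space.}

Let $A$ and $B$ be finite sets of coset representatives for $a(U_\chi)$ in $U_\chi$ and for $b(U_\psi)$ in $U_\psi$. Suppose that $\Psi$ vanishes on $a^ib^j(A \times B)$ for $0 \le i < \deg P$ and $0 \le j < \deg Q$. Then it does so for all $i,j \ge 0$. Let $\varepsilon_{ij}$ be the supremum of $|\Psi|$ on
\[
a^ib^j(U_\chi \times U_\psi) = a^i(U_\chi) \times b^j(U_\psi).
\]
Biadditivity gives $\varepsilon_{ij} \le \max(\varepsilon_{i+1,j},\varepsilon_{i,j+1})$, while uniform continuity gives $\varepsilon_{ij} \to 0$ as $i+j \to \infty$. So $\Psi$ vanishes near $1$. Since $ab$ contracts $V_\chi \times V_\psi$, we get $\Psi = 0$, proving the claim.

The same argument in one variable shows that the continuous additive functions on $V_\psi$ annihilated by a given nonzero polynomial in $b$ form a finite-dimensional space.

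Now let $T \times T$ act on the two variables separately. The annihilator $\mathfrak{a}$ of $\delta_1\Phi$ and $\delta_2\Phi$ has finite codimension in $K[T \times T]$, and $\mathfrak{a}\Phi$ is finite-dimensional by the claim. So the $(T \times T)$-translates of $\Phi$ span a finite-dimensional space. The functions $h = \Phi(v,\cdot)$ are therefore annihilated by a single polynomial in $b$, and $\delta h$ lies in a fixed finite-dimensional $T$-invariant subspace of $\Oc(V_\psi) \otimes \Oc(V_\psi)$. The continuous functions with these two properties form a finite-dimensional $T$-invariant space, and the condition on $\delta h$ places it in $\Oc(V_\psi)$. The same holds in the other variable, so $\Phi \in \Oc(V_\chi) \otimes \Oc(V_\psi)$.
\end{proof}

\begin{prop}\label{prop:polynomial}
For every interval $I$, multiplication and inversion in $N_I$ are polynomial.
\end{prop}

\begin{proof}
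Use induction on $|I|$; the case $|I| \le 1$ is clear. Let $\chi$ and $\psi$ be the extreme roots and write $N_I = V_\chi NV_\psi$. The result holds for $V_\chi N$ and $NV_\psi$. By Lemma~\ref{lem:roots}(ii), $N$ is normal and contains $c(v,w) = vwv\inv w\inv$ for $v \in V_\chi$ and $w \in V_\psi$. It suffices to show that $c$ is polynomial.

Let $\Gamma = N \rtimes N_I$ act on $N$ by $x \mapsto ygxg\inv$. By the inductive hypothesis, this expression is polynomial in $(y,g,x)$. So each element of $\Oc(N)$ lies in a finite-dimensional subspace $\Theta$ that contains the constants and is invariant under $\Gamma$ and $T$. An element of $T$ contracts $\Gamma$, so $\Gamma$ acts unipotently on $\Theta$. Choose a flag $K = \Theta_0 \subseteq \Theta_1 \subseteq \dots \subseteq \Theta$ on whose factors $\Gamma$ acts trivially.

We show by induction on $i$ that $f \circ c$ is polynomial for $f \in \Theta_i$. For $i \ge 1$, the polynomial function
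\[
h(v,x,y) = f(vxv\inv y) - f(x) - f(y)
\]
belongs to $\Theta_{i-1}$ as a function of $x$, and also as a function of $y$. So $h \in \Oc(V_\chi) \otimes \Theta_{i-1} \otimes \Theta_{i-1}$. The identity $c(vv',w) = vc(v',w)v\inv c(v,w)$ gives
\[
\delta_1(f \circ c)(v,v',w) = h(v,c(v',w),c(v,w)),
\]
which is polynomial by induction. The identity $c(v,ww') = c(v,w)wc(v,w')w\inv$ does the same for $\delta_2(f \circ c)$. Since $c$ is $T$-equivariant, Lemma~\ref{lem:biadditive} applies to $f \circ c$.
\end{proof}

In particular, $V_\chi$ acts locally finitely and unipotently on $\Oc(M)$ for each of the two groups $M = \con(s^{\pm 1}_\chi)$. Let $\Ac_\chi$ be the subalgebra of $\Oc(V_\chi)$ generated by the matrix coefficients of these two representations. It is a $T$-invariant Hopf subalgebra. For a product $Y$ of root groups, let $\Ac(Y)$ be the tensor product of the corresponding algebras $\Ac_\chi$.

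\begin{lem}\label{lem:Hopf}
For every interval $I$, the algebra $\Ac(N_I)$ is a Hopf subalgebra of $\Oc(N_I)$. Moreover $\Ac_\chi \neq K$ for some root $\chi$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:polynomial}, $\mathbf{N}_I = \mathrm{Spec}\,\Oc(N_I)$ is an affine group scheme over $K$. As a scheme it is the product of its closed subgroups $\mathbf{V}_\chi = \mathrm{Spec}\,\Oc(V_\chi)$. Let $\mathbf{Z}_\chi$ be the kernel of the action of $\mathbf{V}_\chi$ on the two algebras $\Oc(M)$. Then $\Ac_\chi$ is the algebra of $\mathbf{Z}_\chi$-invariants in $\Oc(V_\chi)$ (see \cite[Chapters~15--16]{Wat}). The group $\mathbf{Z}_\chi$ is normal in $\mathbf{V}_\chi$ and centralizes the other factors of $\mathbf{N}_I$. Hence $\prod_{\chi \in I}\mathbf{Z}_\chi$ is normal in $\mathbf{N}_I$, and $\Ac(N_I)$ is the coordinate ring of the quotient.

Suppose $\Ac_\chi = K$ for all $\chi$. Then each $\mathbf{N}_I$ is the direct product of the groups $\mathbf{V}_\chi$. Take a root $\theta$ and $a \in T$ with $\theta(a) > 0$. The largest Hausdorff elementary abelian quotient of $V_\theta$ is nontrivial. It is a finite-dimensional vector space over $\Fb_p((a)) \cong K$, on which $T$ acts linearly, so a linear functional provides a nonzero additive $f \in \Oc(V_\theta)$. For generic $t$ with $\theta(t) > 0$, the function $f$ extends to a homomorphism on $\con(t)$ killing the other root groups. Thus $f$ vanishes on every $D_\theta(t)$, contradicting Proposition~\ref{prop:perfect}(i).
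\end{proof}

\subsection{Rationality of the group law}

Let $X$ be a finite product of groups $U_\chi$, and let $\Ac(X)$ be the restriction to $X$ of the corresponding algebra $\Ac(Y)$. Say $\varphi: X \to K$ is \defbold{regular} if for each $x \in X$ there is $q \in \Ac(X)$ with $q(x) \neq 0$ and $q\varphi \in \Ac(X)$. Regular functions are continuous and form a subring of the fraction field of $\Ac(X)$. A regular function that vanishes on a nonempty open set is zero.

A map between two such products is regular if it pulls elements of $\Ac$ back to regular functions. Composites of regular maps are regular, and by Lemma~\ref{lem:Hopf} the group operations of $U \cap N_I$ are regular. Say a map $l: X \to U_0$ is \defbold{tame} if, for every root $\psi$, the two maps
\[
X \times U_\psi \to U_\psi, \qquad (x,y) \mapsto l(x)^{\pm 1}\,y\,l(x)^{\mp 1}
\]
are regular.

\begin{lem}\label{lem:opposite}
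For $v \in U_{-\chi}$ and $w \in U_\chi$, write $vw = w'lv'$ with $w' \in U_\chi$, $l \in U_0$ and $v' \in U_{-\chi}$. Then, as functions of $(v,w)$, the maps $w'$ and $v'$ are regular and $l$ is tame.
\end{lem}

\begin{proof}
We may assume $\chi$ and $-\chi$ are both roots. Let $M = \con(s^{\pm 1}_\chi)$ and let $\sigma$ be the representation of $\lev(s_\chi)$ on functions on $M$ given by conjugation. The groups $T$ and $V_{\pm\chi}$ preserve $\Oc = \Oc(M)$, and hence so does $l$.

Fix $a \in T$ with $\chi(a) > 0$, and write $\Oc = \bigoplus_{r > 0}\Oc_r$, where the eigenvalues of $\sigma(a)$ on $\Oc_r$ have absolute value $r$. Since $a$ contracts $V_\chi$, for $y \in V_\chi$ the operator $\sigma(y) - 1$ maps $\Oc_r$ into $\Oc_{<r}$. Likewise for $y \in V_{-\chi}$ it maps $\Oc_r$ into $\Oc_{>r}$.

The operator $\sigma(l)$ preserves $\Oc_r$. To see this, take finite-dimensional $T$-invariant subspaces $\Theta \subseteq \Oc_r$ and $\Theta' \supseteq \sigma(l)\Theta$ of $\Oc$. Since $a^n(l) \in U_0$, the maps $\sigma(a)^n\sigma(l)\sigma(a)^{-n}: \Theta \to \Theta'$ preserve the norm $\sup_{U \cap M}|f|$ for all $n \in \Zb$. A nonzero component $\Theta \to \Oc_{r'}$ with $r' \neq r$ would make these maps unbounded.

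Now let $f \in \Oc_r$, and let $\Theta$ be a finite-dimensional subspace of $\Oc$ that contains $f$ and is invariant under $T$ and $V_{-\chi}$. The vector $h = \sigma(v')\inv f$ satisfies
\[
h \in f + (\Theta \cap \Oc_{>r}), \qquad \sigma(v)\sigma(w)h \in \Oc_{\le r}.
\]
It is the only solution: if $h'$ is the difference of two solutions, then $\sigma(lv')h'$ lies in both $\Oc_{\le r}$ and $\Oc_{>r}$. The displayed conditions form a finite system of linear equations with coefficients in $\Ac_{-\chi} \otimes \Ac_\chi$, uniquely solvable at every point $(v,w)$. By Cramer's rule, the coordinates of $h$ are regular. Letting $f$ and $M$ vary, we conclude that $v'$ is regular. The same argument applied to $w\inv v\inv = v'^{-1}l\inv w'^{-1}$ shows that $w'$ is regular.

For $\psi \neq \pm\chi$, conjugation by $l^{\pm 1}$ on $U_\psi$ is a composite of four conjugations of $U \cap M$ by elements of $U_{\pm\chi}$, so it is regular. For $y \in U_{\pm\chi}$, the matrix coefficients of $\sigma(l^{\pm 1}yl^{\mp 1})$ are polynomials in those of $v,w,v',w'$, their inverses and $y$, so they are regular too. Thus $l$ is tame.
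\end{proof}

\begin{prop}\label{prop:words}
Let $\omega$ be a word map, let $t$ be generic, and let $\omega = n^+ln^-$ be the decomposition into $t$-components. Then $n^+$ and $n^-$ are regular and $l$ is tame.
\end{prop}

\begin{proof}
For a given $\omega$, the conclusion does not depend on $t$. Indeed, suppose it holds for $t$, and let $t'$, $s$ and $\psi$ be as in \eqref{eq:wall}. Then $\omega = m^+wlvm^-$, where $m^{\pm}$, $w$ and $v$ are regular maps to $U \cap \con(s^{\pm 1})$, $U_\psi$ and $U_{-\psi}$. Apply Lemma~\ref{lem:opposite} with $\chi = -\psi$ to write $w(lvl\inv) = v_1l_1w_1$. The $t'$-components of $\omega$ are then
\[
m^+v_1, \qquad l_1l, \qquad (l\inv w_1l)m^-,
\]
which have the required properties.

Now use induction on the length of $\omega$. To multiply on the left by a variable in $U_\chi$, choose $t$ with $\chi(t) > 0$ and apply Lemma~\ref{lem:Hopf}.
\end{proof}

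\subsection{A linear representation}

\begin{prop}\label{prop:linear}
There are a closed normal subgroup $R$ of $E$ of infinite index, commensurated by $T$, and a continuous representation $\rho: E \to \mathrm{GL}_d(K)$, such that $[\ker\rho,E] \le R$.
\end{prop}

\begin{proof}
Fix a surjective word map $\omega: X \to E$. By Lemma~\ref{lem:Hopf}, there are a root $\theta$ and a finite-dimensional $T$-invariant subspace of $\Ac_\theta$ containing a nonconstant function. Fix a generic $t$ with $\theta(t) > 0$, and compose these functions with the map $E \to U_\theta$ that takes the $\theta$-coordinate of the first $t$-component. This gives a finite-dimensional space $\Fc$ of functions on $E$. By Proposition~\ref{prop:words}, for each $\varphi \in \Fc$ the function
\begin{equation}\label{eq:triple}
(x_1,y,x_2) \mapsto \varphi(\omega(x_1)\omega(y)\omega(x_2))
\end{equation}
is regular on $X^3$.

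\emph{Step 1: The subgroup $R$.} Put
\[
R = \{g \in E \mid \varphi(agb) = \varphi(ab) \text{ for all } \varphi \in \Fc \text{ and } a,b \in E\}.
\]
This is a closed normal subgroup. It is not open, because some $\varphi$ is nonconstant on every open subgroup of $U_\theta$.

Let $s \in T$. By Lemma~\ref{lem:bounded}, $s$ induces an isomorphism between open subgroups of $E$. On its domain, each $\varphi \circ s$ agrees with an element of $\Fc$. So for $g \in R$ near $1$ we have $\varphi(a\,s(g)\,b) = \varphi(ab)$ for all $a,b$ near $1$. Both sides pull back to regular functions on $X^2$, so the equation holds for all $a,b \in E$. Thus $s$ maps an open subgroup of $R$ into $R$. As $s$ was arbitrary, $T$ commensurates $R$.

\emph{Step 2: A Noetherian local ring.} Let $\Bc$ be the $K$-algebra generated by the \defbold{translates} $y \mapsto \varphi(ayb)$, for $\varphi \in \Fc$ and $a,b \in E$. Using $\omega$, we regard $\Bc$ as a ring of regular functions on $X$. By compactness of $X^3$, there is a finite-dimensional subspace $P \subseteq \Ac(X)$ with the following property: at each point of $X^3$, the functions \eqref{eq:triple} are quotients of elements of $\Ac(X) \otimes P \otimes \Ac(X)$ with nonvanishing denominator. Hence, for every $x \in X$, the algebra $\Bc$ lies in the local ring $\Lc_x$ of $K[P]$ at $x$.

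The fraction field of $\Bc$ is contained in that of $K[P]$, so it is finitely generated over $K$. Choose a finitely generated subalgebra $\Bc_1 \subseteq \Bc$ with the same fraction field, and a nonzero $q \in K[P]$ with $\Bc_1 \subseteq K[P][1/q]$. By generic freeness, this extension becomes flat after inverting some nonzero $q' \in \Bc_1$. Fix $x \in X$ with $q(x)q'(x) \neq 0$. Let $\nf$ be the maximal ideal of $\Lc = \Lc_x$, and put $\mf = \Bc \cap \nf$.

The ring $\Lc$ is faithfully flat over the local ring of $\Bc_1$ at $x$. That local ring is therefore the intersection of $\Lc$ with the fraction field of $\Bc_1$, so it equals $\Bc_\mf$. In particular $\Bc_\mf$ is Noetherian with residue field $K$, and $\Bc/\mf^n$ is finite-dimensional for each $n$.

\emph{Step 3: The representation.} Let $e = \omega(x)$. The action $\kappa_g(y) = ege\inv yg\inv$ of $E$ on itself fixes $e$ and permutes the translates. It therefore induces a representation $\rho_n$ of $E$ by automorphisms of the algebra $\Bc/\mf^n$.

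This representation is continuous. By faithful flatness and Krull's intersection theorem, $\Bc/\mf^n$ embeds in the finite-dimensional algebra $\Lc/(\mf^n\Lc + \nf^N)$ for some $N$. By the choice of $P$, the image there of the translate \eqref{eq:triple} depends continuously on $(x_1,x_2)$. As $\omega$ is a quotient map, the image of the translate $y \mapsto \varphi(ayb)$ depends continuously on $(a,b)$. Since the translates generate $\Bc$, continuity follows.

Finally, by Krull's theorem we can choose $n$ so that $\nf^n$ meets the linear span of $P \cdot P$ trivially. Let $g \in \ker\rho_n$ and let $f$ be a translate. Then $f \circ \kappa_g - f$ lies in $\nf^n$. Being a difference of two translates, it has a numerator in the span of $P \cdot P$ and a denominator that is a unit of $\Lc$. So it is zero. Thus $\varphi(agyg\inv b) = \varphi(ayb)$ for all $\varphi \in \Fc$ and $a,y,b \in E$, which means that $[g,E] \le R$. Take $\rho = \rho_n$.
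\end{proof}

\section{The characterization of the higher-rank simple algebraic groups}\label{sec:classification}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Suppose (i) holds. A maximal split torus contains a discrete copy of $\Zb^2$. Then (iii) and (iv) follow from \cite[Theorems~2.2 and~2.6]{CS} and \cite{HM}.

Suppose (iv) holds, and let $O$ be a proper open subgroup. Then $O$ has infinite index, so $\ell^2(G/O)$ has no nonzero fixed vector. The indicator function of $O$ is a matrix coefficient of this representation, so $O$ is compact. Thus (ii) holds.

Now suppose (ii) or (iii) holds. It is enough to show that $G$ is algebraic. Indeed, an algebraic group of rank one acts properly on a tree, and in that case some nontrivial element of $T$ would lie in a compact open subgroup. If $G$ is a $p$-adic Lie group, it has a linear open subgroup by Ado's theorem, and Theorem~\ref{thm:CS} applies. By Proposition~\ref{prop:types}, we may therefore assume we are in the setting of Section~\ref{sec:charp}. Let $R$ and $\rho$ be as in Proposition~\ref{prop:linear}.

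\emph{Case 1: (iii) holds.} The group $E$ is infinite and normal in $U$, so it is open. It is then just infinite, so $R = \triv$. Hence $\ker\rho$ is central in $E$, and is trivial by Proposition~\ref{prop:closed}(i). By Theorem~\ref{thm:CS}, $G$ is algebraic.

\emph{Case 2: (ii) holds.} Let $S$ be the abstract subgroup generated by the root groups. It is normalized by $\grp{T,U} = G$, so it is dense. By \cite[Corollaries~1.2 and~1.4]{CRW}, $S$ is the Tits core of $G$ and is abstractly simple. By Lemma~\ref{lem:bounded} we have $E \le S \le \grp{E,T}$, so $S$ commensurates both $E$ and $R$. We give $S$ the group topology in which $E$ is a compact open subgroup; note that $E$ has countable index.

If $R$ were nontrivial, it would have countable index in its normal closure $S$, and so would be open in $E$. Hence $R = \triv$ and $\ker\rho$ is central in $E$. The elements of $S$ with open centralizer form a normal subgroup. It is proper, because $E$ is topologically finitely generated and not virtually abelian, so it is trivial. Thus $\rho$ is faithful. By Lemma~\ref{lem:bounded} and Theorem~\ref{thm:CS}, $S$ is algebraic. The inclusion of $S$ in $G$ is then a closed map \cite[Proposition~2.1]{CS}, so $G = S$ as topological groups.
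\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quotient}]
Let $G$ and $T$ be the group and the subgroup in question. Then $G = \grp{t,O}$ for every $t \in T \setminus \triv$ and every open subgroup $O$, so $G$ is compactly generated. A nontrivial discrete quotient would be cyclic and contain $\Zb^2$, so $G$ has no nontrivial discrete or compact quotient. By \cite[Theorem~A]{CM}, $G$ has a nondiscrete topologically simple quotient. The image of $T$ in that quotient satisfies Theorem~\ref{mainthm}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:padic}]
We may assume that the homomorphism is nontrivial, so that its kernel is finite. There is a continuous homomorphism with finite kernel from $L' = \mathrm{SL}_3(\Qb_p)$ or $\mathrm{Sp}_4(\Qb_p)$ to $L$ (see \cite[I.1.6.2]{Mar}). Let $T$ be the group of diagonal matrices in $L'$ whose entries are powers of $p$, identified with its image in $G$.

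Let $t \in T \setminus \triv$. The contraction groups of $t$ and $t\inv$ in $L$ are the unipotent radicals of opposite proper parabolic subgroups, so they generate $L$. Hence $G_t$ contains the image of $L$, and in particular $T$. For $t' \in T$, the normalizer of $G_t$ is open and contains $t'$, so it contains $\con(t')$. Since $t' \in G_t$, we get $\con(t') \le G_t$. Thus $H = G_t$ does not depend on $t$.

By Lemma~\ref{lem:normalizer}, each $Z_s$ is normalized by $H$ and by all compact $T$-invariant subgroups. Let $B$ be a factor of a tidy subgroup $U$ as in Lemma~\ref{lem:flat}. By Lemma~\ref{lem:tidy}(ii), $B \subseteq \con(t)\bigcap_{t' \in T}t'(B)$ for some $t \in T$. So each $Z_s$ is normal in the open subgroup $\grp{H,U}$. The groups $Z_s$ lie in $U$, so the closed subgroup $C_1$ they generate is compact. Replacing $G$ with $\grp{H,U}/C_1$, we may assume by Lemma~\ref{lem:detect} that all elements of $T$ have trivial nub. In particular Lemma~\ref{lem:roots} applies.

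Let $W$ be a factor of a root group $V_\theta$ in Lemma~\ref{lem:GW}(i), other than the $p$-adic factor. Let $Y \cong \Qb_p$ be a root subgroup of $L'$ whose root is not proportional to $\theta$. Then $W$ and the image of $Y$ lie in different direct factors of a common group $\con(t)$, so they commute. These subgroups $Y$ generate $L'$, so $T$ centralizes $W$, and $W = \triv$. Thus every $\con(t)$ is a $p$-adic Lie group.

Fix $t \in T \setminus \triv$ and a tidy subgroup $U$, and let $C_2$ be the centralizer of $G_t$ in $U \cap \lev(t)$. This is a compact normal subgroup of the open subgroup $O = G_t(U \cap \lev(t))$, and it meets $\con(t^{\pm 1})$ trivially. By Lemma~\ref{lem:tidy}(ii), the contraction groups of $t^{\pm 1}$ on $O/C_2$ are the images of $\con(t^{\pm 1})$, so they are closed $p$-adic Lie groups. The image of $U \cap \lev(t)$ acts faithfully on their product. By Lemma~\ref{lem:prop}, $O/C_2$ is a $p$-adic Lie group.
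\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:abelian}]
By \cite[Theorem~1.1]{ReidAb}, $A$ is one of $\Rb^n$, $\Fb_q((z))$, $\Qb^n_q$ and $\Qb_q(\aleph_0)$, with $q$ prime. The first is impossible, because $L$ acts trivially on $\Rb^n$. In the remaining cases, apply Theorem~\ref{thm:padic} to $A \rtimes L$. Minimality gives $A \le O$ and $A \cap C = \triv$. So $A$ is a $p$-adic Lie group, and hence $A \cong \Qb^n_p$.
\end{proof}

\begin{example}\label{ex:sharp}
The group of type-preserving automorphisms of the $(p+1)$-regular tree is simple and has the Howe--Moore property \cite{BM}. It contains $\mathrm{PSL}_2(\Qb_p)$, and hence a discrete copy of $\Zb$, but it is neither algebraic nor a $p$-adic Lie group. So Theorems~\ref{mainthm} and~\ref{thm:padic} do not extend to rank one.

Neretin's groups are compactly generated and simple, and contain copies of $\Zb^2$ in which no nontrivial element normalizes a compact open subgroup (see the introduction of \cite{ReidFlat}). So the just infinite condition cannot be dropped from Theorem~\ref{mainthm}(iii).

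Finally, let $L$ be as in Theorem~\ref{thm:padic}, let $W$ be a compact open subgroup of $L$, and let $G = (\Zb/2\Zb)^{L/W} \rtimes L$. The only open subgroup containing $L$ is $G$ itself, which is not a $p$-adic Lie group. So the compact subgroup $C$ in Theorem~\ref{thm:padic} is needed.
\end{example}

\end{document}
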